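# A Hasse principle for partition regularity of forms in many variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which smooth forms of degree $d\ge2$ in more than $27(d-1)2^d$ variables are partition regular. Such a form is partition regular if and only if, over $\mathbb R$ and over every $\mathbb Q_p$, it has a zero whose coordinates are power series with lowest coefficient $1$. This criterion is decidable. We also determine which of these forms are density regular, and prove a Roth-type theorem in the primes. The analytic input is a restriction estimate with arbitrary weights, derived from Yamagishi's rank dichotomy.

## 1. Introduction

An equation is *partition regular* if every finite colouring of $\mathbb N=\{1,2,\dots\}$ admits a solution whose coordinates all have the same colour. Rado [Ra] proved that $\sum a_ix_i=0$, with all $a_i\neq0$, is partition regular exactly when some nonempty set of coefficients sums to zero.

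Finding such a criterion for nonlinear equations is a central open problem of arithmetic Ramsey theory [DL, BLM, CLP]. Some restriction on the equations is to be expected. Partition regularity of arbitrary forms over $\mathbb Z\setminus\{0\}$ is undecidable if Hilbert's tenth problem over $\mathbb Q$ is undecidable [FJM].

### Previous results

The strongest known classifications concern additive equations.

- Chow, Lindqvist and Prendiville [CLP] proved that Rado's criterion holds for diagonal forms $\sum a_ix_i^d$ in at least $(1+o(1))d\log d$ variables.
- Browning and Prendiville [BP] and Chow [Cho] proved density analogues, the latter in the primes.
- Chapman and Chow [CC] treated $\sum a_iP(x_i)$ and obtained the correct order of magnitude for the number of solutions. Additive systems are treated in [Cha, CPV].

For general equations there are necessary conditions [DL, BLM], and sufficient conditions for special families. Density theorems are known for translation-invariant quadratic forms [Ke, Zh]. To my knowledge, no classification of smooth forms was known in any degree $d\ge 2$, however many variables were allowed.

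### New results

Throughout, $F\in\mathbb Z[x_1,\dots,x_n]$ is a form of degree $d\ge2$, and $\rho(F)$ is the codimension of $\{\nabla F=0\}$ in $\mathbb C^n$. We call $F$ *smooth* if $\rho(F)=n$. A zero $x$ is *nonsingular* if $\nabla F(x)\ne0$. It is *nondegenerate* if its coordinates are also pairwise distinct.

Put $\kappa=(d-1)2^d$. Birch's theorem [Bi] assumes $\rho(F)>\kappa$. **We assume throughout that**
$$\rho(F)>27\kappa. \tag{1}$$

Let $v$ run over the places of $\mathbb Q$, with $\mathbb Q_\infty=\mathbb R$. Call a nonzero Laurent series *monic* if its lowest nonzero coefficient is $1$. Our local condition is:

> $(R_v)$ There are monic $x_1(t),\dots,x_n(t)\in\mathbb Q_v[[t]]$ with $F(x(t))=0$ and $\nabla F(x(t))\ne0$.

For a linear form this is Rado's condition. Implied constants may depend on $F$, and $[N]=\{1,\dots,N\}$.

**Theorem 1.** *The following are equivalent.*

*(a) Every finite colouring of $\mathbb N$ admits a monochromatic nonsingular zero of $F$.*

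*(b) $(R_v)$ holds for every place $v$.*

*(c) For each $r$ and all large $N$, every $r$-colouring of $[N]$ admits $\gg_r N^{n-d}$ monochromatic nondegenerate zeros.*

For smooth $F$, statement (a) is exactly partition regularity. For $I\subseteq[n]$, let $1_I$ be its indicator vector, and let $F_I$ be obtained by setting $x_i=0$ for $i\notin I$.

**Corollary 2.** *Consider smooth forms $F$ with $n>27\kappa$.*

*(i) There is an algorithm that decides whether $F$ is partition regular.*

*(ii) If every $F_I$ with $I\neq\emptyset$ is smooth in its $|I|$ variables, then $F$ is partition regular if and only if $F(1_I)=0$ for some $I\ne\emptyset$.*

In general the criterion involves arithmetic. We show in §6 that
$$D(x_1-x_2)^2=x_1x_3+x_4^2+\dots+x_{200}^2 \tag{2}$$
is partition regular for $D=210$, although it has no monic solution over $\mathbb Q[[t]]$. It is not partition regular for $D=211$.

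**Theorem 3.** *The following are equivalent.*

*(a) For each $\delta>0$ and all large $N$, every $A\subseteq[N]$ with $|A|\ge\delta N$ admits a nonsingular zero in $A^n$.*

*(b) For every $v$, the point $(1,\dots,1)$ lies in the closure of the set of nonsingular zeros in $\mathbb Q_v^n$.*

*(c) Statement (a) holds with $\gg_\delta N^{n-d}$ nondegenerate zeros.*

*For smooth $F$, (b) says simply that $F(1,\dots,1)=0$.*

**Theorem 4.** *Suppose that $F$ is not diagonal and satisfies Theorem 3(b). For each $\delta>0$ and all large $N$, every set $A$ of at least $\delta\pi(N)$ primes up to $N$ admits $\gg_\delta N^{n-d}(\log N)^{-n}$ nondegenerate zeros in $A^n$.*

Some hypothesis like (1) is needed, since $x^3+y^3-z^3$ satisfies every $(R_v)$. For diagonal forms the earlier results need far fewer variables, and we quote [CC] in that case.

### Method

For $f_1,\dots,f_n:[N]\to\mathbb C$ and $\alpha\in\mathbb T=\mathbb R/\mathbb Z$, put $\|f_i\|^2=N^{-1}\sum_x|f_i(x)|^2$ and
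$$S(\alpha;f)=N^{-n}\sum_{x\in[N]^n}e(\alpha F(x))\prod_i f_i(x_i),\qquad H(\alpha)=\min_{q\ge1}\max\big(q,\,N^d\|q\alpha\|_{\mathbb T}\big),$$
where $e(y)=e^{2\pi iy}$.

**Theorem 5.** *There is $\theta\in(0,1)$ such that*
$$N^d\int_{\mathbb T}|S(\alpha;f)|^\theta\,d\alpha\ll\prod_i\|f_i\|^\theta. \tag{3}$$
*If $F$ is not diagonal, there is $c\in(0,1)$ such that, for all $Q\ge1/2$,*
$$N^d\int_{H(\alpha)>Q}|S(\alpha;f)|\,d\alpha\ll Q^{-c}\prod_i\|f_i\|. \tag{4}$$

The starting point is the dichotomy that Yamagishi [Y1, Y2] introduced to count prime zeros. Either some bipartition of the variables has a cross term of large rank, in which case Cauchy–Schwarz removes the weights, or rank is almost subadditive over blocks of variables.

In the second case Yamagishi finds one block of large rank and uses the bilinear structure of the primes. We find three such blocks and use almost orthogonality, which needs no information about the weights. The device of comparing two frequencies on one block comes from Liu and Zhao [LZ].

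Estimate (4) converts colourings of $[N]$ into measurable colourings of $[0,1]\times\widehat{\mathbb Z}$. We study these by topological recurrence, in the manner of Furstenberg and Weiss [FW]. Necessity of $(R_v)$ comes from resolution of singularities.

## 2. The dichotomy and Weyl's inequality

Unused variables do not affect $\rho$. For forms of degree $d$ we use the following facts.

- $\rho(G+G')\le\rho(G)+\rho(G')$. This is the dimension theorem for the two singular loci, which are cones.
- $\rho(G_I)\le\rho(G)$. Multiply the variables outside $I$ by $t$, let $t\to0$, and use upper semicontinuity of the dimension of the projective singular locus.
- $\rho(G)\le2$ if $G$ has a linear factor, and $\rho(G)\ge1$ if $G\ne0$.

The next lemma is a version of [Y2, Definition 4.1 and Lemma 4.2].

**Lemma 6.** *One of the following holds.*

*(I) Some partition $[n]=I\sqcup J$ has $\rho(F-F_I-F_J)>4\kappa$.*

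*(II) Some partition $[n]=I_1\sqcup I_2\sqcup I_3$ has $\rho(F_{I_j})>6\kappa$ for $j=1,2,3$.*

*Proof.* Suppose (I) fails. Restricting cross terms gives, for all disjoint $I,J$,
$$\rho(F_{I\cup J})\le\rho(F_I)+\rho(F_J)+4\kappa .$$
Adding one index to $I$ raises $\rho(F_I)$ by at most $2$. So we may choose $I_1$ with $6\kappa<\rho(F_{I_1})\le6\kappa+2$. Since $\rho(F)>26\kappa+4$, the complement of $I_1$ has rank greater than $16\kappa+2$. Choose $I_2$ inside it in the same way. The remaining block has rank greater than $6\kappa$. ∎

The set $\{H\le Q\}$ has measure at most $2Q^2N^{-d}$. Hence
$$\int_{\mathbb T}H(\alpha)^{-b}\,d\alpha\ll_b N^{-d}\qquad(b>2). \tag{5}$$
Also $H(\alpha)\le N^{d/2}$, by Dirichlet's theorem.

We need Birch's bound without logarithmic losses. Let $u$ be the uniform probability measure on $\{-N,\dots,N\}$, and let $\nu$ be its $(d+1)$-fold convolution. By restricting $d$ of the summands to $[0,N/d]$, we see that $\nu(x)\gg1/N$ on $[N]$.

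**Lemma 7.** *Let $G$ be an integral form of degree $d$ in $\ell$ variables. Uniformly over real polynomials $g$ of degree less than $d$,*
$$\big|\mathbb E_{y\sim\nu^{\otimes\ell}}\,e(\alpha G(y)+g(y))\big|\ll_G H(\alpha)^{-2\rho(G)/\kappa}.$$

*Proof.* Call the left side $E$. Write $y=y_1+\dots+y_{d-1}+z$ with independent vectors $y_j\sim u^{\otimes\ell}$ and $z\sim(u*u)^{\otimes\ell}$. Apply Cauchy–Schwarz $d-1$ times, duplicating each $y_j$ in turn, and put $h_j=y_j-y_j'$.

The resulting phase is affine in $z$. The coefficient of $z_i$ is $\alpha\Psi_i(h)$, where $\Psi_i(h)=\partial_{h_1}\cdots\partial_{h_{d-1}}\partial_iG$. Averaging over $z$ first gives
$$E^{2^{d-1}}\ll N^{-\ell(d-1)}\sum_{|h|_\infty\le2N}\ \prod_{i}\big(1+N\|\alpha\Psi_i(h)\|_{\mathbb T}\big)^{-2}.$$

Let $M(X,\eta)$ count the $h$ with $|h|_\infty\le X$ and $\|\alpha\Psi_i(h)\|_{\mathbb T}<\eta$ for all $i$. Put $P=4N$ and divide $\mathbb T^\ell$ into half-open cubes of side $1/P$. Taking differences in $h_{d-1}$ shows that each cube contains $(\alpha\Psi_i(h))_i$ for at most $M(P,1/P)$ values of $h$. The suprema of the product over the cubes have bounded sum. Therefore, for $1\le X\le P$,
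$$E^{2^{d-1}}\ll P^{-\ell(d-1)}M(P,1/P)\ll X^{-\ell(d-1)}M(X,X^{d-1}P^{-d}).$$
The second inequality is Davenport's shrinking lemma, in the form given in [LZ, Lemma 3.2].

Take $X=c_GH(\alpha)^{1/(d-1)}$ with $c_G$ small. Then $X\le P$, and we may assume $X\ge1$. If a counted $h$ had $q=|\Psi_i(h)|\ne0$, then both $q$ and $N^d\|q\alpha\|_{\mathbb T}$ would be less than $H(\alpha)$, which is impossible.

So every counted $h$ lies on the cone $\Psi_1=\dots=\Psi_\ell=0$. This cone meets the diagonal $h_1=\dots=h_{d-1}$ in the singular locus of $G$, so it has codimension at least $\rho(G)$. Hence $E^{2^{d-1}}\ll X^{-\rho(G)}$. ∎

By Lemma 7 and (5), a form in $\ell$ variables with $\rho>\kappa$ has $O(N^{\ell-d})$ zeros in $[N]^\ell$. Setting $x_i=x_j$ lowers $\rho$ by at most $2$, and $F$ has $O(N^{n-\rho(F)})$ singular zeros. Thus **only $O(N^{n-d-1})$ zeros of $F$ in $[N]^n$ are degenerate**, and we may ignore degeneracy in all lower bounds.

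## 3. Proof of Theorem 5

Put $a_i=\overline{f_i}/(N\nu)$ on $[N]$ and $a_i=0$ elsewhere. Then $\|a_i\|_{L^2(\nu)}\ll\|f_i\|$, and
$$S(\alpha;f)=\langle e(\alpha F),\,a_1\otimes\dots\otimes a_n\rangle_{L^2(\nu^{\otimes n})}.$$
By homogeneity we may assume $\|a_i\|_{L^2(\nu)}=1$ and prove (3) and (4) with the products of norms omitted. In particular $|S|\le1$.

For a partition $[n]=I\sqcup J$, write $x=(y,z)$ and define
$$T_\alpha:L^2(\nu^{\otimes J})\to L^2(\nu^{\otimes I}),\qquad (T_\alpha b)(y)=\mathbb E_z\,e(\alpha F(y,z))\,b(z).$$
Then
$$|S|^4\le\|T_\alpha\|^4\le\operatorname{tr}\big((T_\alpha^*T_\alpha)^2\big)=\mathbb E\,e\big(\alpha[F(y,z)-F(y,z')-F(y',z)+F(y',z')]\big).$$
The form in brackets restricts to $F-F_I-F_J$ on $y'=0$, $z'=0$. So Lemma 7 gives
$$|S(\alpha;f)|\ll H(\alpha)^{-\rho(F-F_I-F_J)/(2\kappa)}. \tag{6}$$
In case (I) of Lemma 6 the decay exponent exceeds $2$, and (3) follows from (5).

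**Case (II).** Let $I$ be one of the three blocks, and let $a=\bigotimes_{i\in I}a_i$. The kernel of $T_\beta^*T_\alpha$ is
$$\mathbb E_y\,e\big(\alpha F(y,z)-\beta F(y,z')\big).$$
As a polynomial in $y$, the phase is $(\alpha-\beta)F_I(y)$ plus terms of lower degree. Lemma 7 therefore gives
$$\|T_\beta^*T_\alpha\|\ll H(\alpha-\beta)^{-2\rho(F_I)/\kappa}. \tag{7}$$

Fix $0<\tau<1$. Let $P_\alpha$ be the orthogonal projection onto the eigenspaces of $T_\alpha T_\alpha^*$ with eigenvalue greater than $\tau^2$. By the singular value decomposition,
$$\|(1-P_\alpha)T_\alpha\|\le\tau,\qquad P_\alpha=T_\alpha R_\alpha\ \text{ for some }R_\alpha\text{ with }\|R_\alpha\|\le\tau^{-1}. \tag{8}$$
Hence $\|P_\beta P_\alpha\|\le\min(1,\tau^{-2}\|T_\beta^*T_\alpha\|)$.

Choose $s<1/6$ such that $s\rho(F_{I_j})>\kappa$ for all three blocks. Using $\min(1,w)\le w^s$, (7) and (5), we obtain
$$M:=\sup_\alpha\int_{\mathbb T}\|P_\beta P_\alpha\|\,d\beta\ll\tau^{-2s}N^{-d}.$$
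Let $B=\int\|P_\alpha a\|^2d\alpha=\langle\int P_\alpha a\,d\alpha,\,a\rangle$. Then
$$B^2\le\iint\langle P_\alpha a,P_\beta a\rangle\,d\alpha\,d\beta\le\iint\|P_\beta P_\alpha\|\,\|P_\alpha a\|\,\|P_\beta a\|\,d\alpha\,d\beta\le MB .$$
Thus
$$\int_{\mathbb T}\|P_\alpha a\|^2\,d\alpha\ll\tau^{-2s}N^{-d}. \tag{9}$$

Write $a^{(j)}$ and $P^{(j)}_\alpha$ for the vector and projection attached to $I_j$. In the inner product defining $S$, replace the three vectors $a^{(j)}$ by $P_\alpha^{(j)}a^{(j)}$ one at a time. By (8), each replacement costs at most $\tau$. Since $e(\alpha F)$ is a unit vector,
$$|S(\alpha;f)|\le3\tau+\prod_{j=1}^3\|P^{(j)}_\alpha a^{(j)}\|.$$
If $|S|>4\tau$, then $\|P_\alpha^{(j)}a^{(j)}\|^2>\tau^{2/3}$ for some $j$. So (9) yields
$$\operatorname{meas}\{\alpha:|S(\alpha;f)|>4\tau\}\ll\tau^{-2/3-2s}N^{-d}.$$
This proves (3) for any $\theta\in(2/3+2s,1)$.

Finally, suppose $F$ is not diagonal. Then the cross term is nonzero for some singleton $I$, and (6) gives $|S|\ll H^{-1/(2\kappa)}$. Together with (3), this proves (4) with $c=(1-\theta)/(2\kappa)$. ∎

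### Diagonal forms

The supersaturation theorems of [CC] include the following statements. Let $s\ge2d^2$, let $b_1,\dots,b_s$ be nonzero integers, and let $N$ be large.

- If some nonempty set of the $b_i$ sums to zero, every $r$-colouring of $[N]$ has a class containing $\gg_rN^{s-d}$ solutions of $\sum b_ix_i^d=0$.
- If $\sum b_i=0$, every subset of $[N]$ of density at least $\delta$ contains $\gg_\delta N^{s-d}$ solutions.

Suppose $F=\sum_{i\le s}b_ix_i^d$ with $s=\rho(F)$. The lowest-order terms in $(R_\infty)$ give a vanishing subsum. The colour class supplied by [CC] has size $\gg_r N$, because (3) implies $N^d\int|S|\ll\prod\|f_i\|$. So the $n-s$ unused variables can be chosen in $\gg_r N^{n-s}$ ways.

This proves (b)⇒(c) in Theorem 1 for diagonal $F$. The same implication in Theorem 3 follows from the second statement. **In §§4, 5 and 7, $F$ is not diagonal.**

## 4. The local model

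Let $K_\infty=[0,1]$, $K_p=\mathbb Z_p$ and $K=\prod_vK_v=[0,1]\times\widehat{\mathbb Z}$. Let $m$ be the product of Lebesgue and Haar probability measures. For $f:[N]\to\mathbb C$ put
$$\mu_f=N^{-1}\sum_{x\in[N]}f(x)\,\delta_{(x/N,\,x)}.$$
We write $f_N\to\phi$ if $\mu_{f_N}\to\phi m$ weakly along a given sequence $N\to\infty$. Since $\mu_1\to m$, any sequence with $0\le f_N\le1$ has a subsequence converging to some $\phi$ with $0\le\phi\le1$.

Give $\Omega=\mathbb R\times\mathbb Q/\mathbb Z$ the product of Lebesgue and counting measure. For $\xi=(\beta,a/q)$ with $\gcd(a,q)=1$, put $h(\xi)=q\max(1,|\beta|)$. For finite complex measures $\mu_i$ on $K$, whose points we write as $(u_i,z_i)$, put
$$\mathcal S(\xi;\mu)=\int_{K^n}e\big(\beta F(u)+aF(z)/q\big)\,d\mu_1\cdots d\mu_n .$$

If $N^d>2Q^2$, the map $\xi\mapsto a/q+\beta N^{-d}$ is a bijection from $\{h\le Q\}$ to $\{H\le Q\}$. It carries $h$ to $H$ and multiplies measure by $N^{-d}$. Moreover
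$$S(a/q+\beta N^{-d};f)=\mathcal S(\xi;\mu_{f_1},\dots,\mu_{f_n}). \tag{10}$$

**Proposition 8.** *For $\phi_i\in L^2(m)$ and $Q\ge1/2$,*
$$\int_{h>Q}|\mathcal S(\xi;\phi_1m,\dots,\phi_nm)|\,d\xi\ll Q^{-c}\prod_i\|\phi_i\|_2. \tag{11}$$
*The multilinear form $\Lambda(\phi_1,\dots,\phi_n)=\int_\Omega\mathcal S(\xi;\phi_1m,\dots,\phi_nm)\,d\xi$ has the following properties.*

*(i) It is bounded, and jointly weakly continuous on bounded subsets of $L^2(m)^n$.*

*(ii) If $|f_{i,N}|\le1$ and $f_{i,N}\to\phi_i$, then*
$$N^{d-n}\sum_{x\in[N]^n,\ F(x)=0}\ \prod_if_{i,N}(x_i)\longrightarrow\Lambda(\phi_1,\dots,\phi_n).$$

*Proof.* The integrand defining $\mathcal S$ is a uniform limit of sums of products of continuous functions on $K$. So, for measures of bounded total variation, weak convergence of each $\mu_i$ implies pointwise and bounded convergence of $\mathcal S$.

For continuous $\phi_i$, apply (4) and (10) to $f_{i,N}(x)=\phi_i(x/N,x)$ on the set $Q<h\le Q'$. Let $N\to\infty$ and then $Q'\to\infty$. This proves (11) for continuous functions, and Fatou's lemma extends it to $L^2(m)$. Taking $Q=1/2$ shows that $\Lambda$ is bounded.

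For the two convergence statements, use bounded convergence on $\{h\le Q\}$, which has finite measure. The tails are uniformly small by (11) and (4). Here the left side in (ii) equals $N^d\int_{\mathbb T}S\,d\alpha$, and sequences suffice in (i) because the weak topology on bounded sets is metrisable. ∎

We abbreviate $\Lambda(\phi,\dots,\phi)$ to $\Lambda(\phi)$. For the rest of this section, assume that $F$ has a nonsingular zero in $(0,1)^n$ and in every $\mathbb Z_p^n$.

**Proposition 9.** *We have $\Lambda(1)>0$. There are probability measures $\sigma_v$ on $K_v^n$ such that, with $\sigma=\bigotimes_v\sigma_v$,*
$$\Lambda(\phi_1,\dots,\phi_n)=\Lambda(1)\int_{K^n}\prod_i\phi_i(y_i)\,d\sigma(y) \tag{12}$$
*for all bounded Borel $\phi_i$. They have the following properties.*

*(S1) Every neighbourhood in $K_v^n$ of a nonsingular zero has positive $\sigma_v$-measure. If $v=\infty$, the zero is assumed to lie in $(0,1)^n$.*

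*(S2) For $0\ne a\in K_v$, the image of $\sigma_v$ under $x\mapsto ax$ is at most $|a|_v^{d-n}\sigma_v$.*

*(S3) There is $C_0$ such that $\sigma\{y:y_i\in E\}\le C_0\,m(E)^{1/2}$ for all $i$ and all Borel $E\subseteq K$.*

*Proof.* Write $\Omega=\bigoplus_v\Omega_v$, where $\Omega_\infty=\mathbb R$ and $\Omega_p=\mathbb Z[1/p]/\mathbb Z$. Suppose $\phi_i=\prod_v\phi_{i,v}$ with $\phi_{i,v}\in C(K_v)$, almost all equal to $1$. Then $\mathcal S=\prod_v\mathcal S_v(\xi_v)$.

Taking the functions at all other places to be $1$, we see from (11) that each $\mathcal S_v$ is integrable on $\Omega_v$. Taking all of them to be $1$ gives $\sum_p\sum_{\xi_p\ne0}|\mathcal S_p(\xi_p)|<\infty$. Thus $\Lambda(\phi_1,\dots,\phi_n)=\prod_v\int_{\Omega_v}\mathcal S_v$, and this product converges absolutely.

Consider the nonnegative kernels
$$W_{\infty,k}(y)=k\max(0,1-k|y|)=\int_{\mathbb R}\Big(\frac{\sin(\pi\beta/k)}{\pi\beta/k}\Big)^2e(\beta y)\,d\beta,$$
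$$W_{p,k}(y)=p^k1_{p^k\mid y}=\sum_{a\bmod p^k}e(ay/p^k),$$
where $k$ is real in the first formula. By dominated convergence,
$$\int_{K_v^n}W_{v,k}(F(x))\prod_i\phi_{i,v}(x_i)\,dx\longrightarrow\int_{\Omega_v}\mathcal S_v\qquad(k\to\infty).$$
By Stone–Weierstrass, the measures $W_{v,k}(F(x))\,dx$ converge weakly.

Near a nonsingular zero we may use $F$ as one of the local coordinates. This shows that the limit satisfies (S1). In particular it is nonzero, so $\Lambda(1)>0$. Let $\sigma_v$ be its normalisation. The substitution $x\mapsto ax$ in the approximating measures gives (S2).

We now have (12) for product functions, and hence for all continuous $\phi_i$. Since $\Lambda$ is bounded on $L^2(m)$, each marginal of $\sigma$ has a density in $L^2(m)$. This gives (S3). It also extends (12) to bounded Borel functions, by approximating them in $L^2(m)$ with uniformly bounded continuous functions. ∎

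For a finite set $V$ of places containing $\infty$, write $K=K_V\times K^V$, $m=m_V\times m^V$ and $\sigma=\sigma_V\times\sigma^V$. Put $\eta=(2nC_0)^{-2}$, which **does not depend on $V$**. For Borel $A\subseteq K$ define
$$A[V]=\big\{b\in K_V:\ m^V\{z:(b,z)\notin A\}\le\eta\big\}.$$
Multiplication in $K$ and $K_V$ is coordinatewise.

**Lemma 10.** *If $\{(a,x)\in K_V\times K_V^n:\ ax_1,\dots,ax_n\in A[V]\}$ has positive $m_V\times\sigma_V$-measure, then $\sigma(A^n)>0$.*

*Proof.* By Fubini's theorem, some $a$ with no zero coordinate has a fibre of positive measure. So (S2) gives $\sigma_V(A[V]^n)>0$. For $b\in A[V]^n$, apply (S3) to the sets $K_V\times\{z:(b_i,z)\notin A\}$. This gives
$$\sigma^V\{(z_i):(b_i,z_i)\in A\text{ for all }i\}\ge1-nC_0\eta^{1/2}=1/2.$$
Now integrate over $b$. ∎

## 5. The local conditions are sufficient

### 5.1. Proof of Theorem 3

The implication (c)⇒(a) is trivial. For (a)⇒(b), apply (a) to the integers in $[(1-\varepsilon)N,N]$ and divide the resulting zero by $N$. At a prime $p$, apply (a) to the integers congruent to $1$ modulo $p^k$.

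Assume (b). By homogeneity, Proposition 9 applies. If (c) fails, there are sets $A_N$ of density at least $\delta$ with $o(N^{n-d})$ zeros. Along a subsequence, $1_{A_N}\to\phi$ with $\int\phi\,dm\ge\delta$ and $\Lambda(\phi)=0$. Then $A=\{\phi>0\}$ satisfies $m(A)>0$ and $\sigma(A^n)=0$.

By martingale convergence, $B=A[V]$ has positive measure for some $V$. Dilations act continuously on $L^1(\prod_{v\in V}\mathbb Q_v)$. So there is a neighbourhood $O$ of $1$ in $K_V$ such that
$$m_V\{a\in B:ay\notin B\}<m_V(B)/(2n)\qquad(y\in O).$$
By (b), homogeneity and (S1), we have $\sigma_V(O^n)>0$. Lemma 10 now gives $\sigma(A^n)>0$, a contradiction. ∎

### 5.2. Proof of (b)⇒(c) in Theorem 1

**Lemma 11.** *If $(R_v)$ holds, there are integers $w_{v,i}\ge0$ with the following property. For all small nonzero $t\in\mathbb Q_v$, there is a nonsingular zero whose coordinates are $t^{w_{v,i}}(1+o(1))$ as $t\to0$.*

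*Proof.* Let $w_{v,i}$ be the order of $x_i(t)$. Choose $j$ such that $\partial_jF(x(t))$ has finite order $\ell$. Truncate the series modulo $t^L$, where $L>2\ell+\max_i w_{v,i}$. At the resulting point, $|F|\ll|t|^L$ and $|\partial_jF|\asymp|t|^\ell$.

Hensel's lemma, or the intermediate value theorem if $v=\infty$, gives a zero after changing the $j$th coordinate by $O(|t|^{L-\ell})$. Since $L-\ell>\max(\ell,w_{v,j})$, this zero is nonsingular and has the required shape. ∎

Assume (b). By Lemma 11 and homogeneity, Proposition 9 applies. Suppose that (c) fails for some $r$.

**Step 1: a compact space of counterexamples.** Let $\Delta\subset\mathbb R^r$ be the simplex of probability vectors. Put
$$\mathcal X=\{\phi=(\phi^1,\dots,\phi^r)\in L^2(m;\mathbb R^r):\ \phi\in\Delta\text{ a.e., and }\Lambda(\phi^j)=0\text{ for all }j\},$$
with the weak topology. It is compact by Proposition 8(i). It is nonempty by Proposition 8(ii), applied to a sequence of colourings with $o(N^{n-d})$ monochromatic zeros.

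Put $\pi_\infty=1/2$ and $\pi_p=p$. Let $\Sigma\subset K$ be the commutative monoid of elements $(\pi_v^{e_v})_v$, where the integers $e_v\ge0$ are almost all zero. For $g\in\Sigma$ let $(D_g\phi)(y)=\phi(gy)$. This is a bounded linear operator, so it is weakly continuous. It preserves $\mathcal X$ by (12) and (S2).

By Zorn's lemma there is a minimal nonempty closed invariant set $\mathcal X_0\subseteq\mathcal X$. Every orbit in $\mathcal X_0$ is dense in it.

**Step 2: a weakly open set of small norm diameter.** Define $\varepsilon>0$ by $\varepsilon^2=\eta/(72nr^2)$. Let $M=\sup_{\psi\in\mathcal X_0}\|\psi\|_2^2$, and choose $\phi\in\mathcal X_0$ with $\|\phi\|_2^2>M-\varepsilon^2$. The set
$$\mathcal U=\{\psi\in\mathcal X_0:\langle\psi,\phi\rangle>M-\varepsilon^2\}$$
is open in $\mathcal X_0$ and contains $\phi$. Every $\psi\in\mathcal U$ satisfies $\|\psi-\phi\|_2^2<2\varepsilon^2$.

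Choose a finite set $V\ni\infty$ and a continuous $\Phi:K_V\to\Delta$ with $\|\phi-\Phi\|_2<\varepsilon$. Then choose a product neighbourhood $O$ of $1$ in $K_V$ such that every $y\in O$ satisfies:

- $y_\infty\ge1/2$, and $y_p\in\mathbb Z_p^\times$ for the primes $p\in V$;
- $|\Phi(ay)-\Phi(a)|<\varepsilon$ for all $a\in K_V$.

Dilation by $y\in O$ has norm at most $\sqrt2$ on $L^2$. Since $3\sqrt2+1<6$,
$$\int_K|\psi(ay,z)-\Phi(a)|^2\,dm(a,z)<36\varepsilon^2\qquad(\psi\in\mathcal U,\ y\in O). \tag{13}$$

**Step 3: recurrence.** Let $g_i\in\Sigma$ have coordinate $\pi_v^{w_{v,i}}$ at $v\in V$ and coordinate $1$ elsewhere. Apply Lemma 11 with $t=\pi_v^k$. At the real place, multiply the zero by a fixed number slightly less than $1$. By (S1), there is $k_0\ge1$ such that
$$Y_k=g_1^kO\times\dots\times g_n^kO$$
has positive $\sigma_V$-measure for all $k\ge k_0$.

By minimality and compactness, there are $\gamma_1,\dots,\gamma_L\in\Sigma$ such that every point of $\mathcal X_0$ is sent into $\mathcal U$ by some $D_{\gamma_s}$. For $b\in\mathbb Z_{\ge0}^n$ put $g(b)=\prod_ig_i^{k_0b_i}$. Colour $b$ by the least $s$ with $D_{\gamma_sg(b)}\phi\in\mathcal U$.

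Gallai's theorem (the multidimensional van der Waerden theorem) gives $b$ and $l\ge1$ such that the points $b+le_1,\dots,b+le_n$ have a common colour $s$. Here $e_1,\dots,e_n$ is the standard basis. Put $k=k_0l$ and $\psi=D_{\gamma_sg(b)}\phi$. Then $\psi\in\mathcal X_0$ and $D_{g_i^k}\psi\in\mathcal U$ for every $i$. By (13),
$$\int_K|\psi(ax_i,z)-\Phi(a)|^2\,dm(a,z)<36\varepsilon^2\qquad(x\in Y_k,\ 1\le i\le n). \tag{14}$$

**Step 4: the contradiction.** Fix a Borel representative of $\psi$ and put $A_j=\{\psi^j>0\}$. Since $\psi\in\mathcal X$, we have $\sigma(A_j^n)=0$ for all $j$.

For $a\in K_V$, let $j(a)$ be the least $j$ with $\Phi^j(a)\ge1/r$. Fix $x\in Y_k$. If $ax_i\notin A_{j(a)}[V]$, then the integral over $z$ in (14) is at least $\eta/r^2$. So the set of $a$ for which this happens for some $i$ has measure at most
$$36nr^2\varepsilon^2/\eta=1/2.$$
Since $\sigma_V(Y_k)>0$, one of the sets $A_j$ satisfies the hypothesis of Lemma 10. Hence $\sigma(A_j^n)>0$, a contradiction. ∎

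## 6. The local conditions are necessary

The implication (c)⇒(a) in Theorem 1 is trivial. We prove (a)⇒(b). Let
$$U=\{x:\ x_n=1,\ x_1\cdots x_n\ne0,\ F(x)=0,\ \nabla F(x)\ne0\}.$$
By Euler's identity, $U$ is smooth over $\mathbb Q$. By Hironaka's theorem [Hi], it is a dense open subset of a smooth projective $X$ whose boundary $X\setminus U=\bigcup_j E_j$ is a strict normal crossings divisor. Each $x_i$ is a unit on $U$. Let $a_{ij}$ be its order along $E_j$.

Fix $v$. For a finite set $\Xi$ of continuous unitary characters of $\mathbb Q_v^\times$ and for $\varepsilon>0$, put
$$Z(\Xi,\varepsilon)=\{x\in U(\mathbb Q_v):|\chi(x_i)-1|<\varepsilon\text{ for all }\chi\in\Xi\text{ and all }i\}.$$
This set is nonempty. Indeed, colour $y\in\mathbb N$ by the position of $(\chi(y))_{\chi\in\Xi}$ in a fine finite partition of the torus. Take a monochromatic nonsingular zero and divide it by its last coordinate.

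These sets have the finite intersection property, and $X(\mathbb Q_v)$ is compact. So some $P\in X(\mathbb Q_v)$ lies in all their closures.

Label the boundary components through $P$ as $E_1,\dots,E_l$, where $l=0$ is allowed. Choose regular parameters $z_1,\dots,z_{n-2}$ at $P$ such that $z_j$ defines $E_j$ for $j\le l$. Near $P$ we have
$$x_i=u_i\prod_{j\le l}z_j^{a_{ij}}, \tag{15}$$
where each $u_i$ is regular and nonzero at $P$. Consider the subgroup
$$\Gamma=\Big\{\Big(\prod_{j\le l}c_j^{a_{ij}}\Big)_{i\le n}:\ c_j\in\mathbb Q_v^\times\Big\}\subseteq(\mathbb Q_v^\times)^n .$$
By Smith normal form, an automorphism of $(\mathbb Q_v^\times)^n$ carries $\Gamma$ to a product of groups $\{c^k:c\in\mathbb Q_v^\times\}$ with $k\ge0$. Each factor is open or trivial, so $\Gamma$ is closed.

Let $\chi$ be a character of $(\mathbb Q_v^\times)^n$ that is trivial on $\Gamma$. By (15), $\chi(x)=\chi(u(x))$ for $x\in U(\mathbb Q_v)$ near $P$. By the choice of $P$, every neighbourhood of $P$ contains such points with $\chi(x)$ arbitrarily close to $1$. Hence $\chi(u(P))=1$.

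Pontryagin duality now gives $u(P)\in\Gamma$. So there are $c_j\in\mathbb Q_v^\times$ with
$$u_i(P)\prod_{j\le l}c_j^{a_{ij}}=1\qquad(1\le i\le n).$$
In the completed local ring $\mathbb Q_v[[z_1,\dots,z_{n-2}]]$, substitute $z_j=c_jt$ for $j\le l$ and $z_j=0$ otherwise. This defines a point of $U(\mathbb Q_v((t)))$. Its $i$th coordinate is monic, of order $\sum_{j\le l}a_{ij}$. Multiplying by a power of $t$ gives $(R_v)$. Theorem 1 is proved. ∎

**Proof of Corollary 2.** (i) The argument above shows that, if $F$ is partition regular, then each $(R_v)$ holds with a vector of orders $w$ from one finite set $\mathcal W$. This set consists of the vectors $(\sum_{j\in J}a_{ij})_i$, for sets $J$ of boundary components, translated to have least entry $0$. It is computable, because resolution in characteristic zero is algorithmic [BM].

For such a $w$ we have $x(0)\ne0$, so $\nabla F(x(0))\ne0$ by smoothness. By Hensel's lemma, a monic zero with orders $w$ exists if and only if one exists modulo $t^{1+\max w_i}$. This is a finite system of polynomial equations over $\mathbb Z$ in the coefficients.

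Thus $F$ is partition regular if and only if one computable first-order sentence holds in $\mathbb R$ and in every $\mathbb Q_p$. Truth in $\mathbb R$ is decidable by Tarski's theorem. Truth in $\mathbb Q_p$ for all $p$ is decidable by the theorem of Ax [Ax].

(ii) The lowest-order terms of a monic zero give $F(1_I)=0$, where $I$ indexes the coordinates of least order. Conversely, suppose $F(1_I)=0$. Smoothness of $F_I$ gives $j\in I$ with $\partial_jF(1_I)\ne0$. Put $x_i=1$ for $i\in I\setminus\{j\}$ and $x_i=t$ for $i\notin I$. Hensel's lemma supplies $x_j\in1+t\mathbb Q[[t]]$, so every $(R_v)$ holds. ∎

**The example (2).** For $D\ne0$ the form is smooth, and $200>27\kappa=108$. We claim that $(R_v)$ holds exactly when $Dc^2=k$ for some $c\in\mathbb Q_v$ and some integer $1\le k\le198$.

This is necessary because the right side of (2) is a sum of $198$ monic series. For sufficiency, take $x_1=1$ and $x_2=1-ct$. Set $k-1$ of $x_4,\dots,x_{200}$ equal to $t$ and the others equal to $t^2$. Then take $x_3=t^2-(198-k)t^4$.

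For $D=211$ the condition fails at $v=211$. For $D=210$ it has no rational solution, but it holds at every place:

- At $\infty$, take $k=1$.
- For $p\le7$, the integers up to $21$ represent every square class of $\mathbb Q_p^\times$.
- For $p>7$, take $k=1$ if $210$ is a quadratic residue. Otherwise one of $2,3,5,7$ is a nonresidue, and we take that as $k$.

## 7. Dense sets of primes

Let $\lambda(x)=\log x$ for prime $x$, and $\lambda(x)=0$ otherwise. Let $m^\times$ be the product of Lebesgue and Haar probability measures on $K^\times=[0,1]\times\widehat{\mathbb Z}^\times$. The prime number theorem in progressions gives $\mu_\lambda\to m^\times$. We need analogues of (11) and (4).

**Lemma 12.** *For $Q\ge1/2$, $\phi_i\in L^2(m^\times)$ and $|f_i|\le\lambda$,*
$$\int_{h>Q}|\mathcal S(\xi;\phi_1m^\times,\dots,\phi_nm^\times)|\,d\xi\ll Q^{-c/2}\prod_i\|\phi_i\|_{L^2(m^\times)},$$
$$N^d\int_{H>Q}|S(\alpha;f)|\,d\alpha\ll Q^{-c/2}.$$

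*Proof.* By dyadic summation it suffices to treat heights in $(Q,2Q]$. Let $L$ be the least common multiple of the positive integers up to $2Q$. If $g$ depends only on $(u,z\bmod L)$, then Mertens' theorem gives
$$\int|g|^2dm^\times\le\frac L{\varphi(L)}\int|g|^2dm\ll\log(4Q)\int|g|^2dm. \tag{16}$$
So on such functions $\phi_im^\times$ agrees with some $\phi_i'm$, where $\|\phi_i'\|_{L^2(m)}\ll(\log4Q)^{1/2}\|\phi_i\|_{L^2(m^\times)}$. This replacement leaves $\mathcal S$ unchanged on $\{h\le2Q\}$. Now (11) gives the first bound.

For the second bound we may assume $N$ is large. Since $\|f_i\|^2\ll\log N$, estimate (4) suffices when $Q\ge(\log N)^{n/c}$.

For smaller $Q$, divide $(0,1]$ into $\lceil Q^5\rceil$ equal intervals $J$. Let $\mathcal G$ be the span of the functions $1_J(u)e(az/q)$, over reduced fractions $a/q\in\mathbb Q/\mathbb Z$ with $q\le2Q$. These functions are orthogonal in $L^2(m)$. Their number and their moduli are $(\log N)^{O(1)}$. Expanding the square and using the Siegel–Walfisz theorem and (16), we get
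$$\int|g|^2d\mu_\lambda=\int|g|^2dm^\times+O\big(\|g\|_{L^2(m)}^2\big)\ll\log(4Q)\,\|g\|_{L^2(m)}^2\qquad(g\in\mathcal G).$$
By Cauchy–Schwarz and duality, $\mu_{f_i}$ agrees on $\mathcal G$ with $\phi_i'm$ for some $\phi_i'\in\mathcal G$ of norm $O((\log4Q)^{1/2})$.

For $h(\xi)\le2Q$, replace $e(\beta F(u))$ by its average on each product of the intervals $J$. This leaves $\mathcal S(\xi;\phi'm)$ unchanged and alters $\mathcal S(\xi;\mu_f)$ by $O(Q^{-4})$. The two are then equal, because the new integrand lies in $\mathcal G^{\otimes n}$.

The set $\{h\le2Q\}$ has measure $O(Q^2)$. So (10) and (11) give the bound $O(Q^{-c}(\log4Q)^{n/2}+Q^{-2})$, which suffices. ∎

**Proof of Theorem 4.** Once (4) and (11) were available, §4 and §5.1 used no other estimate. With Lemma 12 in their place, the same proofs apply to $(K^\times,m^\times)$ and to weights bounded by $\lambda$. Here $K_p=\mathbb Z_p^\times$, and Theorem 3(b) supplies the required nonsingular zeros with unit coordinates.

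For $A$ as in the theorem, the measure $\mu_{\lambda1_A}$ has mass $\gg\delta$. The argument of §5.1 therefore gives
$$\sum_{x\in A^n,\ F(x)=0}\ \prod_i\log x_i\gg_\delta N^{n-d}.$$
Divide by $(\log N)^n$ and discard the $O(N^{n-d-1})$ degenerate zeros. ∎

Taking every $f_i=\lambda$ also gives the asymptotic formula for prime zeros of non-diagonal forms under (1). For comparison, [Y2] and [LZ] require more than $d^24^d$ variables. See [DY] for recent work on that problem; we claim no record for it.
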